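\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\pf}{\noindent{\em Proof.}\ }
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\II}{\mathcal I}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ep}{\varepsilon}
\newcommand{\De}{\Delta}
\newcommand{\ph}{\varphi}
\newcommand{\tM}{\widetilde M}

\begin{document}

\title{THE MIRROR THEOREM WITH NON-TORIC MODULI}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

In this paper Givental's mirror theorem for the quintic \cite{G1} is extended
to all K\"ahler moduli of all the Calabi--Yau $3$-folds that Batyrev \cite{B}
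constructed from reflexive polytopes. Such a $3$-fold $X$ is a hypersurface in
a toric variety, and in general it carries divisor classes that do not come
from the ambient space. Its mirror $Y$ then has deformations that cannot be
obtained by varying its equation. The usual hypergeometric series see neither.

In Section 2 we replace the equation of $X$ by a system of equations read off
from a graph. In Section 3 we show that this makes all divisor classes toric,
and compute the Gromov--Witten invariants. In Sections 4 and 5 the transposed
system yields the deformations of $Y$ and their periods. The graph itself is
constructed in Section 6. With the notation
$(D)_d=\prod_{m\le d}(D+m)/\prod_{m\le 0}(D+m)$, the result is as follows.

\bigskip

\noindent{\bf Theorem.} {\em Let $X$ and $Y$ be the Calabi--Yau $3$-folds of an
arbitrary $4$-dimensional reflexive polytope and of its polar, and let
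$h=h^{1,1}(X)=h^{2,1}(Y)$.

{\rm (a)} For a suitable nondegenerate equation, $X$ has an embedding
$\iota:X\to Z$ as a complete intersection in a projective toric orbifold with
$H^2(Z,\QQ)=H^2(X,\QQ)$. Let $D_s$ be the classes of the homogeneous
coordinates and $L_k$ those of the equations; they are given by {\rm (\ref{DL})}
below. The formula
\[
\iota_*I(t)=e^{t}\sum_{\be}e^{t\be}\,
\frac{\prod_k L_k\cdot(L_k)_{L_k\be}}{\prod_s (D_s)_{D_s\be}},
\qquad t\in H^2(X,\CC),
\]
defines a series $I=I_0+\dots+I_3$, $I_j\in H^{2j}(X,\CC)$, which converges near
a large radius limit. In the variable $T=I_1/I_0$,
\[
\frac{I}{I_0}=e^{T}\Big(1+\sum_{\be\ne0}N_\be\, e^{T\be}\,(\be-2[pt])\Big),
\]
where $N_\be$ is the genus $0$ Gromov--Witten invariant of $X$ in the class
$\be\in H_2(X,\QQ)=H^4(X,\QQ)$.

{\rm (b)} Transposing the exponent matrix of these equations gives a family of
smooth projective Calabi--Yau $3$-folds which contains $Y$, for a suitable choice
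of its crepant resolution. Near the limit the family is locally complete, and
the $2h+2$ components of $I$ form a basis of the space of all periods of a
holomorphic $3$-form $\Omega$.

{\rm (c)} The flat isomorphism $H^{even}(X,\CC)\to H^3(Y,\CC)$ that takes $I$ to
$\Omega$ takes the filtration by derivatives of $I$ to the Hodge filtration, and
preserves the pairings up to a constant. In particular, for
$\widehat\Omega=\Omega/I_0$ and derivatives in $T$ along any $u,v,w\in H^2(X)$,
\[
\int\widehat\Omega\wedge\partial_u\partial_v\partial_w\widehat\Omega
={\rm const}\cdot\Big(\int_Xuvw+\sum_{\be\neq0}N_\be\,(u\be)(v\be)(w\be)\,e^{T\be}\Big).
\]}

\medskip

For the quintic this is the theorem of \cite{G1} (see also \cite{LLY}). Its
extension to toric hypersurfaces \cite{G2} concerns the ambient part of
$H^2(X)$, which the monomial--divisor map \cite{AGM} matches with the polynomial
deformations of $Y$; see \cite{CK}. That extension computes only the sums of the
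$N_\be$ over the classes with a common image in the toric variety. Iritani
\cite{I} identified the corresponding ambient and residual variations of Hodge
structure, and T.-J.~Lee \cite{Le} recently proved the hyperplane conjecture on
the periods of the polynomial family.

Less was known about the remaining moduli. Berglund, Katz and Klemm \cite{BKK}
treated examples by changing the polytope. Mavlyutov \cite{M} realized
non-polynomial deformations as toric complete intersections, one edge of the
polytope at a time. When only one edge is involved, our family is essentially
his. The difficulty is to treat all edges together, because edges that meet
share a monomial. This is done by the Main Lemma of Section 2.

The Gromov--Witten input is the quasimap wall-crossing theorem of J.~Wang and
Y.~Zhou \cite{W,Z}, conjectured in \cite{CFK}. The idea of reaching non-ambient
classes by changing the presentation of the target appears in \cite{JSZ}.
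Transposition of exponents is the mirror construction of Hori--Vafa \cite{HV} and
Clarke \cite{Cl}. The graph of Section 6 was suggested by Lakshmibai--Seshadri
paths \cite{Li} and by dimer models \cite{GK}.

The theorem is stated with complex coefficients and for curve classes modulo
torsion. We do not treat integral structures, or the non-toric moduli of
complete intersections of higher codimension.

\section{Toric hypersurfaces}

Let $M\cong\ZZ^4$, let $\De\subset M_\RR$ be a reflexive polytope, and let
$\De^\circ\subset M^*_\RR$ be its polar, defined by $\lan m,\rho\ran\ge-1$ for
$m\in\De$. Denote by $R$ the set of lattice points on the $2$-faces of
$\De^\circ$. A Laurent polynomial $F$ in the characters $\chi^m$, with Newton
polytope $\De$, is {\em nondegenerate} if its part on each face, including
$\De$, defines a smooth hypersurface in the torus.

We recall the construction of \cite{B}. Take a projective toric variety defined
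by a triangulation of $\partial\De^\circ$ that uses all lattice points. The
cells lying in the $2$-faces are unimodular and define a smooth open subset $U$.
For nondegenerate $F$ the closure $X$ of $\{F=0\}$ lies in $U$ and meets all
its orbits transversally. It is a smooth projective Calabi--Yau $3$-fold, and
its deformation class does not depend on $F$. Exchanging $\De$ and $\De^\circ$
gives $Y$, and $h^{2,1}(Y)=h^{1,1}(X)$. Only the triangulations of the $2$-faces
matter.

Call an edge $E$ of $\De$ {\em special} if its lattice length $\ell=\ell(E)$ is
at least $2$ and the dual $2$-face $E^\circ$ has an interior lattice point. For
every such point $\rho$,
\begin{equation}\label{edge}
\lan m,\rho\ran=-1\ \text{ on } E,\qquad
\lan m,\rho\ran\ge0\ \text{ at all other lattice points of }\De .
\end{equation}
Let $\xi$ be the character of a primitive vector along $E$. The part of $F$ on
$E$ is a monomial times $(\xi-\xi_1)\cdots(\xi-\xi_\ell)$. Accordingly the
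toric divisor of $\rho$ cuts $X$ in $\ell$ disjoint components $D_{\rho,j}$,
on which $\xi=\xi_j$. All other points of $R$ give irreducible divisors.

Let $D_i$, $i\in\II$, be all these components, and let $\rho_i\in R$ be the
corresponding points. By \cite[\S4.4]{B}, $H^2(X,\QQ)$ is generated by the
$D_i$, subject only to the relations $\sum_i\lan m,\rho_i\ran D_i=0$. The sum
defining $I$ runs over the lattice
\[
\Lambda=\Big\{\be=(d_i)\in\ZZ^\II:\ \sum d_i\rho_i=0\Big\}\subset H_2(X,\QQ),
\qquad d_i=D_i\be .
\]
By the hard Lefschetz theorem the algebra $H^{even}(X,\QQ)$ is generated by
$H^2$. We give it the skew pairing $\int_X x^*y$, where $x^*=(-1)^jx$ on $H^{2j}$.

\section{Networks}

A {\em network} consists of finite sets $K$ of {\em nodes} and $A$ of {\em arcs}.
An arc $\al$ has an {\em exponent} $m_\al\in M$, a {\em head}
$g(\al)\in K\sqcup\{0\}$, and a list of {\em tails} in $K$, recorded by a vector
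$b_\al\in\ZZ_{\ge0}^K$. Arcs with head $0$ are called {\em final} and have at
most two tails. The other arcs have at most one.

A {\em walk} to a node $k$ is a chain of arcs that starts with a tailless arc
and ends at $k$. A {\em term} is a final arc together with a walk to each of
its tails. We identify a term with its vector of multiplicities $\pi\in\ZZ^A$.
The exponent of a walk, a term or a directed cycle is the sum of the exponents
of its arcs. We require that
\begin{itemize}
\item every directed cycle has exponent $0$, and every arc occurs in a term;
\item the exponents of the terms lie in $\De$ and include all lattice points of
$\partial\De$.
\end{itemize}
Given coefficients $c_\al$, consider the equations
\begin{equation}\label{sys}
w_k=\sum_{g(\al)=k}c_\al\chi^{m_\al}w^{b_\al}\quad(k\in K),\qquad
F=1-\sum_{g(\al)=0}c_\al\chi^{m_\al}w^{b_\al}.
\end{equation}
The equations for the $w_k$ are linear, and their determinant does not depend on
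$\chi$. For small generic $c$ they make $w_k$ the sum over the walks to $k$, and
$1-F$ the sum over the terms. These sums are Laurent polynomials, and $F$ has
Newton polytope $\De$.

Given positive {\em costs} $\gamma_\al$, let $\psi(m)$ be the least total cost of
a term with exponent $m$. The function $\psi$ subdivides each proper face of
$\De$. By a {\em cell} we mean the set $\tau$ of lattice points of the face
where $\psi$ meets an affine function supporting it from below.

\bigskip

\noindent{\bf The Main Lemma.} {\em For every $\De$ there is a network with the
following properties.

{\rm (a)} For generic $c$ the polynomial $F$ is nondegenerate.

{\rm (b)} Distinct nodes $k_1,\dots,k_{\ell-1}$ are assigned to each special edge
$E$, and every node is assigned to some edge. Every term with exponent in $E$
passes through all the $k_j$. Certain walks to $k_j$, called $E$-walks,
minimize the pairing of the exponent with every $\sigma\in E^\circ$, and for
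interior $\sigma$ they are the only minimizers. They pass through
$k_1,\dots,k_j$ and avoid $k_{j+1},\dots,k_{\ell-1}$. With a suitable numbering
of the roots, their sum is a monomial times $(\xi-\xi_1)\cdots(\xi-\xi_j)$.

{\rm (c)} For some positive costs, $\psi$ induces a unimodular triangulation of
every $2$-face of $\De$.}

\bigskip

The proof is postponed to Section 6. The next lemma holds for any network. For
generic costs there is a unique cheapest term $\pi_m$ with exponent $m$. Let
$A_\tau$ be the set of arcs used by the $\pi_m$, $m\in\tau$. Put
\[
\tM=M\oplus\ZZ^K,\qquad \mu_\al=(m_\al,\ b_\al-{\bf 1}_{g(\al)})\in\tM,
\]
where ${\bf 1}_k$ is the standard basis and ${\bf 1}_0=0$. A term $\pi$ with
exponent $m$ satisfies $\sum\pi_\al\mu_\al=(m,0)$.

\begin{lem}\label{cell}
Let the costs be generic and let $\tau$ be a cell. Then $A_\tau$ contains no
directed cycle, and the only terms supported in $A_\tau$ are the $\pi_m$,
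$m\in\tau$. After a large constant is added to the costs of all final arcs,
there is $\nu\in\tM^*_\RR$ such that the numbers $\gamma_\al+\lan\mu_\al,\nu\ran$
are non-negative and vanish on $A_\tau$.
\end{lem}

\pf The constant changes neither the cells nor the $\pi_m$. Once it is large,
there is $n\in M^*_\RR$ with $\psi(m)+\lan m,n\ran\ge0$ for all exponents of
terms, with equality exactly on $\tau$. Let $o(k)$ be the minimum of
$\text{cost}+\lan\text{exponent},n\ran$ over the walks to $k$, and put
$\nu=(n,o)$. The numbers $\gamma_\al+\lan\mu_\al,\nu\ran$ are then non-negative.
Along a term they add up to $\text{cost}+\lan\text{exponent},n\ran$, which
vanishes exactly for the $\pi_m$, $m\in\tau$. Along a cycle they add up to its
cost, which is positive. \qed

Fix a network as in the Main Lemma and put $S=\II\sqcup K$. We attach to each
$s\in S$ a label $g(s)\in K\sqcup\{0\}$ and a vector $\nu_s\in\tM^*$.
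\begin{itemize}
\item For $k\in K$, put $g(k)=k$ and $\nu_k=(0,{\bf 1}_k)$.
\item For $i=(\rho,j)$ with $j<\ell$, put $g(i)=k_j$. For all other $i\in\II$
put $g(i)=0$. In both cases $\nu_i=(\rho_i,o_i)$, where $o_i(k)$ is the minimum
over the walks to $k$ of
\[
\lan\text{exponent},\rho_i\ran+(\text{number of visits to }g(i)).
\]
\end{itemize}
The indices $i$ with $g(i)=0$ correspond bijectively to $R$. Let $S_0$ be the
union of this set with $K$. The classes in the Theorem are the $D_i$ and
\begin{equation}\label{DL}
D_k=-\sum_{i\in\II}o_i(k)D_i\quad(k\in K),\qquad
L_k=\sum_{g(s)=k}D_s\quad(k\in K\sqcup\{0\}).
\end{equation}

\begin{prop}\label{pair}
The integers $p_{\al s}=\lan\mu_\al,\nu_s\ran+\delta_{g(\al),g(s)}$ are
non-negative. The $\mu_\al$ span $\tM_\RR$ positively, and the $\nu_s$,
$s\in S_0$, span $\tM^*_\RR$ positively.
\end{prop}

\pf For $s\in K$ the number $p_{\al s}$ is a coordinate of $b_\al$. For $s=i$
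and $\al$ not final, the inequality follows by extending a walk by $\al$. For
$\al$ final, $\lan\mu_\al,\nu_i\ran$ is the minimum of the expression defining
$o_i$ over the terms that end with $\al$. It is at least $-1$. If $g(i)\ne0$, it
is at least $0$ by (\ref{edge}) and part (b) of the Main Lemma.

Suppose $(n,o)$ is non-negative on all $\mu_\al$. Summing along terms shows
that $n\ge0$ on $\De$, so $n=0$. As every arc occurs in a term, all the pairings
vanish. Following walks then gives $o=0$.

Suppose $(m,b)$ is non-negative on $\nu_s$ for $s\in S_0$. Then $b\ge0$. Add to
$m$ the exponents of any $b_k$ walks to each node $k$. The result is
non-negative on $R$, hence zero. By (b) every node is reached by walks with two
different exponents. Therefore $b=0$ and $m=0$. \qed

Let $G\subset(\CC^*)^S$ be the subgroup defined by
$\prod_s x_s^{\lan\mu,\nu_s\ran}=1$ for $\mu\in\tM$. For a generic rational
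character $\theta$, all semistable points of $\CC^S$ are stable, and the quotient
$Z$ is a projective toric orbifold or is empty. Let $W\subset\CC^S$ be the zero
scheme of the polynomials
\begin{equation}\label{eqs}
f_k=\prod_{g(s)=k}x_s-\sum_{g(\al)=k}c_\al\prod_{s}x_s^{p_{\al s}},
\qquad k\in K\sqcup\{0\}.
\end{equation}
On the open torus of $Z$ these are the equations (\ref{sys}) with $F=0$.

\begin{lem}\label{ci}
For generic $c$, the scheme $W$ is a complete intersection. Its semistable part
is reduced and is the closure of its intersection with $(\CC^*)^S$.
\end{lem}

\pf Let $O_J$ be the torus orbit on which exactly the $x_s$, $s\in J$, vanish.
By Bertini's theorem, the $f_k$ that do not vanish identically on $O_J$ cut it
transversally. If $f_k$ vanishes identically, then $J$ contains an index with
label $k$. Hence $W\cap O_J$ has codimension at least $|K|+1$ in $\CC^S$, and $W$
is a complete intersection.

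Equality requires $J$ to consist of one index for each identically vanishing
equation. Every monomial of such an equation contains a variable from $J$, so
$\sum_{s\in J}\nu_s$ is non-negative on all $\mu_\al$. Thus this sum is zero. If
$J\ne\emptyset$, a one-parameter subgroup of $G$ fixes $O_J$, which is therefore
unstable. So every component of $W^{ss}$ meets the open orbit, where $W$ is
smooth. A generically reduced complete intersection is reduced. \qed

The proof used only Proposition \ref{pair}. Hence the lemma also holds for the
transposed system, with variables indexed by $A$ and coefficients indexed by $S_0$.

\section{Gromov--Witten invariants}

Let $X$ be defined by the polynomial $F$ of (\ref{sys}) with generic $c$. Note
that $G$ projects isomorphically onto the subgroup $\prod x_i^{\rho_i}=1$ of
$(\CC^*)^\II$. So its rational characters form the space $H^2(X,\QQ)$, and $x_s$
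has weight $D_s$.

\begin{prop}\label{embX}
For a suitable generic $\theta$, the equations {\rm (\ref{eqs})} cut out $X$ in the
smooth, non-orbifold part of $Z$.
\end{prop}

\pf For $i\in\II$ let $x_i$ be the canonical section of $\mathcal O_X(D_i)$, and
put $x_k=w_k\prod_ix_i^{-o_i(k)}$. We claim that $x_k$ is regular, that is,
${\rm ord}_{D_i}w_k\ge o_i(k)$. If $g(i)=0$ this holds for each monomial of
$w_k$. Let $i=(\rho,j)$ with $j<\ell$. The sum of the $E$-walks to $k_j$ has the
factor $\xi-\xi_j$, which vanishes on $D_i$. This proves the claim for $k=k_j$.
For other $k$, cut each walk that visits $k_j$ at its last visit. The
initial pieces add up to $w_{k_j}$, and the claim follows. We obtain a morphism
$X\to[W/G]$.

Let $\theta_0$ be the restriction of an ample class of the original toric
variety. Put $\eta=\sum l\,D_{\rho,l}$, summed over all pairs $(\rho,l)\in\II$.
We show that every point $x\in X$ is stable for $\theta=\theta_0+\ep\eta$ with
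small $\ep>0$. This means that $\theta$ is interior to the cone spanned by the
$D_s$ with $x_s(x)\ne0$.

Let $\tau\subset R$ be the cell whose orbit contains $x$, and let
$V\subset H^2(X)$ be spanned by the $D_i$ with $\rho_i\notin\tau$. By ampleness,
$\theta_0$ is a combination of all these $D_i$ with positive coefficients. It
therefore suffices to write $\eta$, modulo $V$, as a positive combination of
classes that span $H^2/V$ and belong to coordinates not vanishing at $x$.

The points of $\tau$ are linearly independent, so $\sum_{\rho_i=\rho}D_i\in V$
for every $\rho$. Hence $V=H^2$ unless $\tau$ contains interior points of
$E^\circ$ for a special edge $E$. In that case $\tau\subset E^\circ$ and
$\xi(x)=\xi_j$ for some $j$. Let $B_l$ be the sum of the $D_{\rho,l}$ over these
interior points $\rho\in\tau$. The classes $D_{\rho,l}$ with $l\ne j$ span
$H^2/V$, and their coordinates do not vanish at $x$. For $r<j$, part (b) of the
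Main Lemma shows that $x_{k_r}(x)$ is a non-zero multiple of
$\prod_{l\le r}(\xi_j-\xi_l)\ne0$, and that
$D_{k_r}\equiv-B_1-\dots-B_r$ modulo $V$. Thus
\[
\eta\equiv\sum_l(l-j)B_l\equiv
jD_{k_{j-1}}+\sum_{l<j}l\,B_l+\sum_{l>j}(l-j)B_l \pmod V,
\]
where the first summand on the right is absent for $j=1$. This proves stability,
and we may perturb $\theta$ to make it generic. The case $j=\ell$ also shows
that no $x_k$ vanishes identically on $X$.

At a point of $X$, the $\rho_i$ with $x_i=0$ are distinct and span a cone of $U$.
The open part of $Z$ defined by this condition has trivial stabilizers and maps
to $U$. The composite $X\to U$ is the original embedding, so $X\to Z$ is a closed
embedding. By Lemma \ref{ci} its image is $W^{ss}/G$. \qed

In particular $H^2(Z,\QQ)=H^2(X,\QQ)$. So $\iota^*$ is surjective on even
cohomology, and by Poincar\'e duality $\iota_*$ is injective on $H^{even}(X)$.

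The classes $L_k$ need not be nef, so we cannot apply \cite{G2}. We use instead
the following theorem \cite[\S1.12]{Z}; see also \cite{W}, and \cite[\S2]{JSZ}
for the version in which $W$ is an affine scheme.

\medskip

{\em Let $W$ be an affine complete intersection with an action of a reductive
group $G$, such that $W^{ss}=W^s$ is smooth and $X=[W^{ss}/G]$ is a projective
manifold. Consider the quasimaps of degree $\be$ from a parametrized $\CC P^1$
to $X$. Let $\Phi_\be$ be the locus of those that are fixed by rotations and have
all their degree concentrated in a base point at $0$. Then the series
\[
I^{\rm qm}=1+\sum_{\be\ne0} q^\be\,({\rm ev}_\infty)_*
\frac{[\Phi_\be]^{\rm vir}}{{\rm Euler}(N^{\rm vir})},
\]
with equivariant parameter $\hbar$, is the value of the big $J$-function of $X$
at the input $[\hbar I^{\rm qm}-\hbar]_+(-\hbar)$.}

\medskip

\noindent{\em Proof of part (a) of the Theorem.} In our case a quasimap is a
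collection of binary forms $x_s$ of degrees $D_s\be$ satisfying (\ref{eqs}). On
$\Phi_\be$ they are multiples of powers of one variable. So $\Phi_\be$ is the
intersection of $X$ with the toric stratum $\{x_s=0: D_s\be<0\}$. Its virtual
class is the localized Euler class, on this stratum, of the equations with
$L_k\be\ge0$. The push-forward of this class to $Z$ is
$\prod_{D_s\be<0}D_s\prod_{L_k\be\ge0}L_k$.

A coordinate of class $D$ and degree $d$ contributes to ${\rm Euler}(N^{\rm vir})$
the factor $\prod_{m=1}^d(D+m\hbar)$ if $d\ge0$, and
$\prod_{d<m<0}(D+m\hbar)^{-1}$ if $d<0$. An equation contributes the inverse
factor. Hence $I=e^tI^{\rm qm}$ at $\hbar=1$, $q^\be=e^{t\be}$. Since
$\sum L_k=\sum D_s$, the series $I^{\rm qm}$ is homogeneous of degree $0$. The
input of the $J$-function therefore consists of a multiple of $\hbar$ and a
divisor class. The dilaton and divisor equations show that $I/I_0$ is the small
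$J$-function at $T=I_1/I_0$. For a Calabi--Yau $3$-fold this function is the
right side of the formula in (a) (see \cite{CK}).

If the summand of $\be$ is non-zero, its toric stratum is not empty. Then
$\theta$ is a positive combination of a basis of classes $D_s$ with $D_s\be\ge0$,
and so $\theta\be\ge{\rm const}\cdot|\be|$ with a positive constant. By
Stirling's formula and $\sum L_k=\sum D_s$, the coefficients grow at most
exponentially in $|\be|$. Thus $I$ converges when ${\rm Re}\,t$ is near a large
negative multiple of $\theta$. This is the limit meant in the Theorem. \qed

\section{The mirror family}

Take costs as in part (c) of the Main Lemma, add a large constant on the final
arcs, and perturb them to be generic and rational. Let $Z^\circ$ be the projective
toric orbifold of the polytope
\[
\{\nu\in\tM^*_\RR:\ \gamma_\al+\lan\mu_\al,\nu\ran\ge0\ \text{ for all }\al\},
\]
with homogeneous coordinates $y_\al$, $\al\in A$. For $a\in\CC^\II$, and $a_k=1$
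for $k\in K$, define $Y_a\subset Z^\circ$ by the transposed equations
\begin{equation}\label{mir}
\prod_{g(\al)=k}y_\al=\sum_{g(s)=k}a_s\prod_\al y_\al^{p_{\al s}},
\qquad k\in K\sqcup\{0\}.
\end{equation}
On the open torus, with characters $z^\nu$, they read
$\sum_{g(s)=k}a_sz^{\nu_s}=1$.

\begin{prop}\label{embY}
Let $a_i=0$ for $g(i)\ne0$, and let the other $a_i$ be generic. Then $Y_a$ lies in
the smooth, non-orbifold part of $Z^\circ$ and is Batyrev's mirror $Y$.
\end{prop}

\pf On the open torus the equations with $k\in K$ become $z^{\nu_k}=1$ and
define the subtorus $M\otimes\CC^*$. The last equation becomes
$\sum_{\rho\in R}a_\rho z^\rho=1$. Let $U^\circ$ be the smooth toric variety of the
triangulation of the $2$-faces of $\De$ by $\psi$, and let $Y\subset U^\circ$
be the closure of this hypersurface. By the transposed Lemma \ref{ci} (the
normalization $a_k=1$ is achieved by rescaling), it suffices to extend the
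inclusion of tori to an injective immersion of $U^\circ$ into the non-orbifold
part of $Z^\circ$.

Let $\tau$ be a cell in a $2$-face. By Lemma \ref{cell} the $\mu_\al$,
$\al\in A_\tau$, span a cone of $Z^\circ$. Its interior contains the interior of
the cone over $\tau$, and distinct cells give distinct sets $A_\tau$. It remains
to show that this cone is unimodular and that the map of affine charts is a
closed embedding.

Let $\Lambda_\tau$ be the kernel of the composite $\ZZ^{A_\tau}\to\tM\to\ZZ^K$.
It contains the strictly positive vector $\sum_{m\in\tau}\pi_m$, so it is
generated by its non-negative elements. Since $A_\tau$ has no directed cycle,
each of these is a sum of terms, as one sees by tracing back from a final arc.
By Lemma \ref{cell} it is a sum of terms $\pi_m$. Thus the $\pi_m$ form a basis of
$\Lambda_\tau$, which maps isomorphically onto the direct summand $\ZZ\tau$ of $M$.
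Again because there are no cycles, the image of $\ZZ^{A_\tau}$ in $\ZZ^K$ is a
coordinate sublattice. It follows that $\ZZ^{A_\tau}\to\tM$ is injective, and that
its cokernel is free and contains $M/\ZZ\tau$ as a direct summand. So the cone is
unimodular, and every invertible monomial on the chart of $\tau$ extends to the
chart of $A_\tau$.

To obtain the remaining coordinates of the chart we need, for each $m\in\tau$, an
arc used exactly once by $\pi_m$ and not used by the other $\pi_{m'}$. Some arc
is used by $\pi_m$ alone. Otherwise $2\sum_{m'\ne m}\pi_{m'}-\pi_m$ would be a
non-negative element of $\Lambda_\tau$ with a negative coordinate in our basis.
Suppose that all such arcs are used twice. Then $\pi_m$ consists of two walks,
each containing all of them, and shares its final arc with some $\pi_{m'}$.
Replace one of the walks by the corresponding walk of $\pi_{m'}$. The new term
uses these arcs exactly once, which contradicts Lemma \ref{cell}. \qed

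By properness, there is a Zariski open set of $a$, containing the point just
considered, over which the equations (\ref{mir}) are transversal and $Y_a$ avoids
the orbifold points. These $Y_a$ form a smooth projective family of deformations
of $Y$. The form
\[
\omega=\frac{d\log z}{\prod_k\big(1-\sum_{g(s)=k}a_sz^{\nu_s}\big)},
\]
where $d\log z$ is the invariant volume form of the torus, has no zeros and has
simple poles exactly along the hypersurfaces (\ref{mir}). Indeed, the left
sides of (\ref{mir}) multiply to $\prod y_\al$. Its residue $\Omega$ is thus a
nowhere vanishing holomorphic $3$-form on $Y_a$.

\section{Periods}

Put $t=\sum_i(\log a_i)D_i$, so that $e^{t\be}=a^\be=\prod a_i^{d_i}$. Regard
the $D_s$ and $L_k$ as linear functions of $x\in\Lambda\otimes\CC$, and put
\[
C(x)=\prod_k\Gamma(1+L_kx)\Big/\prod_s\Gamma(1+D_sx).
\]

\begin{prop}\label{per}
For small $a$, some period of $\Omega$ is a non-zero multiple of a power series
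$\varpi=\sum_{\be\in\Lambda}\varpi_\be a^\be$ such that $\varpi_\be=C(\be)$
whenever all $D_s\be\ge0$.
\end{prop}

\pf Let $V_a$ be the $4$-dimensional manifold of non-orbifold points where the
equations (\ref{mir}) with $k\in K$ hold and are transversal. The manifold $V_0$
contains $Y$ and is invariant under $M\otimes\CC^*$, so it contains $U^\circ$. The
compact torus of $M\otimes\CC^*$ bounds a solid torus in $U^\circ$. For small $a$
both deform into $V_a$, and the deformed torus misses $Y_a$. By the exact sequence
$H_3(Y_a)\to H_4(V_a\setminus Y_a)\to H_4(V_a)$, it is homologous to the tube
over a $3$-cycle in $Y_a$.

To compute the period, expand $\omega$ in the $a_i$, take the residues at
$\zeta_k=z^{\nu_k}=1$, and take the constant term in the remaining four variables.
Only the monomials $a^\be$ with $\be\in\Lambda$ survive. The factor with $k=0$
contributes $(L_0\be)!/\prod_{g(i)=0}d_i!$. For $k\in K$ put
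$n=\sum_{g(i)=k}d_i$ and $u=D_k\be$, so that $u+n=L_k\be$. The contribution of
this factor is
\[
\frac{n!}{\prod_{g(i)=k}d_i!}\ \mathop{\rm Res}_{\zeta=1}
\frac{\zeta^{-u-1}d\zeta}{(1-\zeta)^{n+1}}
=-\frac{(u+1)\cdots(u+n)}{\prod_{g(i)=k}d_i!}.
\]
The product of these contributions is $(-1)^{|K|}C(\be)$ when all $D_s\be\ge0$. \qed

\begin{prop}\label{ann}
Every differential operator with coefficients Laurent polynomial in $a$ that
annihilates $\varpi$ also annihilates $I$.
\end{prop}

\pf Write the operator as $\sum_\delta a^\delta P_\delta(a\,\partial/\partial a)$.
Both series are supported on $\Lambda$, so we may treat the cosets of $\Lambda$
separately and assume that all $\delta\in\Lambda$. By Proposition \ref{per},
\begin{equation}\label{rec}
\sum_\delta P_\delta(x-\delta)\,C(x-\delta)=0
\end{equation}
at all lattice points $x$ deep inside the cone where all $D_sx>0$. This open cone
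is not empty, because the $\nu_s$ satisfy a relation with positive coefficients.
The left side of (\ref{rec}) divided by $C(x)$ is a rational function. Hence
(\ref{rec}) holds identically, and the operator annihilates the formal series
\[
\sum_{\be\in\Lambda}e^{t(x+\be)}\ \frac{C(x+\be)}{C(x)}\prod_kL_kx .
\]
Its coefficients are holomorphic at $x=0$. Substituting for each linear function
of $x$ its class in $H^2(Z)$ turns the series into $\iota_*I$. Finally,
$\iota_*$ is injective. \qed

\noindent{\em Proof of parts (b) and (c) of the Theorem.} The Gauss--Manin
connection is algebraic. Let $r\le b_3(Y)=2h+2$ be the dimension, over the
rational functions of $a$, of the span of all derivatives of $[\Omega]$. Near a
general point, the operators annihilating $[\Omega]$ have an $r$-dimensional space
of solutions. It contains the periods and, by Proposition \ref{ann}, the
components of $I$. These $2h+2$ components are linearly independent, because
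the leading term of $I$ is $e^t$ and $H^2$ generates $H^{even}(X)$. So
$r=2h+2$. The derivatives of $[\Omega]$ therefore span $H^3(Y_a)$, and the periods
form another basis of solutions. This gives the flat isomorphism taking $I$ to
$\Omega$.

Near the limit the derivatives of $I$ of order at most $0,1,2,3$ span spaces of
dimension at least $1,\ h+1,\ 2h+1,\ 2h+2$, as those of $e^t$ do. By Griffiths
transversality they lie in the steps of the Hodge filtration, which have exactly
these dimensions. So the two filtrations agree. In particular the Kodaira--Spencer
map is surjective, and the family is locally complete.

Transport the intersection form of $Y_a$ to a constant skew form $(\ ,\ )$ on
$H^{even}(X)$. By the Riemann relations, $I$ is orthogonal to its derivatives of
order at most $2$. The same then holds for its leading term $e^t$. Hence
\[
(e^t,e^{t'})=(e^t,[pt])\int_X\frac{(t'-t)^3}{6}.
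\]
Skew symmetry forces $(e^t,[pt])$ to be constant. Since the $e^t$ span
$H^{even}(X)$, the form is a multiple of $\int x^*y$. The formula for the Yukawa
coupling now follows from (a), because the $J$-function paired with its third
derivative is the structure constant $\int_X(u*v)\,w$ of quantum cohomology. \qed

{\em Control examples.} 1. For the quintic there are no special edges, and we can
take $K=\emptyset$. The five $D_i$ equal the hyperplane class $P$, and $L_0=5P$.
In the variables $u_i=a_iz^{\rho_i}$ the mirror is $\sum u_i=1$, $\prod u_i=e^t$.
This is the situation of \cite{G1}.

2. Let $X$ resolve a hypersurface of degree $9$ in $\mathbb P(1,1,1,3,3)$. It is a
family of plane cubics over $\CC P^2$ with three sections $S_1,S_2,S_3$, which come
from one special edge of length $3$. Here $h=4$, and only the sum of the $S_j$ is
toric. Let $H$ be the hyperplane class of the base and $B=3H+S_1+S_2+S_3$. For the
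network of Section 6, the $D_s$ are
\[
H,\ H,\ H,\ B,\ B,\ S_1,\ S_2,\ S_3,\ B-S_1,\ 2B-S_1-S_2,
\]
and the $L_k$ are $B$, $2B-S_1$, $3B-S_1-S_2$. Let $\be$ be the class of a line
in a fiber meeting $S_1$. Its coefficient in $e^{-t}I$ restricts on
$S_1\cong\CC P^2$ to
\[
\frac{(1+3H)(2+3H)}{1-3H}=2+15H+54H^2,
\]
which gives $N_\be=54$. One can also count these lines directly. A line through the point of $S_1$
lies in the fiber when three conditions, of degrees $3$, $6$ and $9$, hold. The
first determines the slope, and the other two have $6\cdot9=54$ solutions on the base.

\section{Proof of the Main Lemma}

Consider the graph formed by the special edges. Its {\em blocks} are its bridges
and its maximal $2$-connected subgraphs. Call a triangle {\em bad} if it is twice
a unimodular triangle and its three sides are special edges. Call a lattice
point of $\partial\De$ {\em free} if it lies on no special edge.

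\begin{lem}\label{bad}
A block containing a bad triangle is either this triangle, or two bad triangles
with a common side, or a complete graph on four vertices with all triangles bad.
In the last case, called {\em exceptional}, the lattice points of $\De$ outside
these six edges lie on one line through $0$.
\end{lem}

\pf Let $\Theta$ be a bad triangle with vertices $v_1,v_2,v_3$. Call a special edge
{\em attached} if it has exactly one end in $\Theta$. We may assume that an
attached edge exists. Let $m_i$ be the midpoint of the side opposite to $v_i$, and
let $\ph_i$ be a linear function satisfying (\ref{edge}) for this side. On $\Theta$
we have $\ph_i=r_ix_i-1$, where the $r_i$ are positive integers and the $x_i$ are
barycentric coordinates with sum $2$.

The function $\sum\ph_i/r_i$ is non-negative at the lattice points outside $\Theta$.
It is positive at the far end of an attached edge, since two of the $\ph_i$
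increase along this edge from $-1$ in at least two steps. So it is negative on
$\Theta$, where it equals $2-\sum1/r_i$. Hence two of the $r_i$, say $r_1$ and
$r_2$, equal $1$. Replacing $\ph_3$ by $\ph_3+(r_3-1)(\ph_1+\ph_2)$, we may assume
that $r_3=1$ too. Now $\ph_i(m_j)=-\delta_{ij}$ and $\ph_i(v_i)=1$. The function
$\ph_i$ cannot decrease along an edge attached at $v_i$. So all three $\ph_i$ are
at least $1$ at the far end of every attached edge.

Let $\lambda\ne0$ be a linear function vanishing on $\Theta$. For a special edge
$E$ other than the sides, a function $\rho$ as in (\ref{edge}) has the form
\[
\rho=b\lambda-\sum c_i\ph_i,\qquad c_i=\lan m_i,\rho\ran\ge0 .
\]
If $b\ne0$, then $E$ contains all lattice points of $\De$ with $b\lambda<0$, and
such points exist. If $b=0$, then $\rho\le-\sum c_i$ at the far end $v_4$ of any
attached edge. This forces $\rho=-\ph_i$ for some $i$, and $E=[v_i,v_4]$.

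Suppose first that $b\ne0$ for all $E$. An attached edge contains at least two
points with $b\lambda<0$, so no other edge has $b$ of the same sign. If there are
two attached edges, they end on opposite sides of $\lambda=0$, and there are no
further special edges. So the block is $\Theta$.

Otherwise we may assume that $[v_1,v_4]$ is special with $b=0$, and then all
attached edges end at $v_4$. If there is no other one, the block is again $\Theta$.
If $[v_2,v_4]$ is special, it also has $b=0$, for otherwise it would contain the
interior lattice points of $[v_1,v_4]$. Thus $(\ph_1,\ph_2)$ takes the values
$(1,-1)$, $(-1,1)$, $(1,1)$ at $v_1,v_2,v_4$. So both edges have length $2$, and
the triangle $v_1v_2v_4$ is bad. The same applies to $[v_3,v_4]$. If all three
edges are special, then both $\ph_i$ and $-\ph_i$ are non-negative at the lattice
points outside the six edges, so these points lie on the line $\ph_1=\ph_2=\ph_3=0$.
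\qed

In Steps 1--3 we assume that the exceptional case does not occur.

\medskip

{\em Step 1. The network.} For each end $v$ of a special edge take a copy of the
time interval $[0,1]$, called the {\em track} of $v$. For $0<t<1$ let $H_t$ be the
graph of the special edges $E$ with $t\,\ell(E)\in\ZZ$. For each block of $H_t$,
join the tracks of its vertices by a {\em junction} at time $t$. On each track,
put the junctions with the same time in any order.

A junction is a single node through which all its tracks pass, unless the block
contains a bad triangle. In that case $t=1/2$, and by Lemma \ref{bad} the block
is $v_1v_2v_3$ or $v_1v_2v_3\cup v_1v_2v_4$. The junction then has one node $ij$
for each edge $[v_i,v_j]$, and the tracks pass through them in the order
\begin{equation}\label{junc}
v_1:\ 14,12,13;\qquad v_2:\ 23,12,24;\qquad v_3:\ 13,23;\qquad v_4:\ 24,14 .
\end{equation}
For a single triangle omit everything involving the index $4$. The three nodes of
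each bad triangle form a directed cycle.

The nodes cut the tracks into arcs. The first arc of a track has no tail, and the
last is final. An arc on the track of $v$ from time $t$ to time $t'$ gets the
exponent $(t'-t)v$. To make the exponents integral, choose for each node, of time
$t$, a track $v$ through it, subtract $tv$ from the exponents of the entering
arcs, and add $tv$ to those of the leaving arcs. This works because
$t(v-v')\in M$ for tracks joined at time $t$, and it does not change the
exponents of terms or cycles. Finally add a tailless final arc with exponent $m$
for each free point $m$.

A term running along the tracks has a piecewise constant {\em velocity} $v(t)$,
whose values are vertices of $\De$. Its exponent is $\int_0^1v(t)\,dt$, which
lies in $\De$ by convexity. All lattice points of special edges arise in this
way. Cycles take no time and have exponent $0$. So we have a network.

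\medskip

{\em Step 2. Property (b).} Let $E=[v,v']$ be special. Let $k_j$ be the node of $E$
at time $j/\ell$, that is, the single node of its block or its node in
(\ref{junc}). We claim that a walk which arrives at this time on $v$ or $v'$, and
leaves it on $v$ or $v'$, passes through $k_j$. The blocks of a graph are
attached to one another in a tree-like way. So the junctions of time $j/\ell$ and
the arcs between them form a forest, and the walk must enter and leave the
junction of $E$ along $v$ or $v'$. For a single node this proves the claim. For
(\ref{junc}) it is checked edge by edge:
\begin{itemize}
\item For $E=12$ the walk enters at $14$ or $23$; for $E=23$, at $23$ or $13$; for
$E=14$, at $14$ or $24$. If it is not yet at the node of $E$, its only next step,
other than leaving on a wrong track, leads to that node.
\item For $E=13$ the walk leaves from $13$ or $23$; for $E=24$, from $24$ or $14$.
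The same argument applies backwards.
\end{itemize}

The $E$-walks are the walks whose velocity takes only the values $v,v'$. They have
the required minimizing property, since for $\sigma\in E^\circ$ we have
$\lan v,\sigma\ran=\lan v',\sigma\ran=-1$, and for interior $\sigma$ no other vertex
gives $-1$. Terms with exponent in $E$ also have only these velocities. The
assertions about visits follow from the claim. Between the times $(j-1)/\ell$ and
$j/\ell$ the velocity of an $E$-walk is constant, because $t(v-v')\notin M$ there,
and both values occur. Cut the walks at their last visit to $k_{j-1}$. This shows
that the sum of the $E$-walks to $k_j$ is the corresponding sum for $k_{j-1}$ times
a monomial and a linear binomial in $\xi$. The same argument applies to the first
and last time intervals, and the last one gives the part of $F$ on $E$.

\medskip

{\em Step 3. Properties (c) and (a).} Number all vertices $v_1,\dots,v_n$ of $\De$
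and choose $\kappa_1>\dots>\kappa_n>\kappa_{n+1}=0$. Give an arc on the track of
$v_r$ from $t$ to $t'$ the cost $\kappa_r(t'^2-t^2)$. A term that spends time
$\lambda_r$ on the track of $v_r$ costs at least
\[
q(\lambda)=\sum_r(\kappa_r-\kappa_{r+1})(\lambda_1+\dots+\lambda_r)^2,
\]
with equality exactly when its velocities occur in the order of increasing $r$.
The form $q$ is strictly convex. Hence so is the function $\psi_0$ on $\De$ whose
value at $m$ is the minimum of $q$ over the convex combinations
$m=\sum\lambda_rv_r$. Give the arc of a free point $m$ the cost $\psi_0(m)-\ep$.
Then increase all costs by generic amounts much smaller than $\ep$.

Now $\psi$ is close to $\psi_0$, so all lattice points of $\partial\De$ are
vertices of the subdivision. For free $m$ the term $\pi_m$ is the arc of $m$. For
$m$ on a special edge, $\pi_m$ has the ends of this edge as its only possible
velocities and changes velocity at most once.

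Let $\tau$ be a cell lying in a $2$-face, or in a facet without free points. We
claim that {\em no node has two different walks to it and two different
continuations from it inside $A_\tau$}.

Suppose that a node of time $t$ does. By Lemma \ref{cell} the four combinations
are terms $\pi_m$ with four different exponents. If one of the walks changed
velocity, both continuations would have the same constant velocity, and hence the
same exponent. The same holds with walks and continuations exchanged. So the
walks have constant velocities $v\ne u$, and the continuations have constant
velocities $v'\ne u'$. Each of $v,u$ either equals or is joined by a special edge to
each of $v',u'$. The four exponents form a parallelogram with sides $t(u-v)$ and
$(1-t)(u'-v')$ and with no other lattice points. Write $t=p/r$ in lowest terms.
The sides are $p$ and $r-p$ times lattice vectors, so $t=1/2$. There are two cases.

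(i) The two pairs meet, say $u=v'$. Then $v\ne u'$, since the exponents are
distinct, and $vuu'$ is a bad triangle. In obvious notation,
\[
\pi(v\to u)+\pi(u\to u')=\pi(v\to u')+\pi(u\to u).
\]
Count on both sides the arcs of the directed cycle of this triangle. By
(\ref{junc}), a term without loops uses one such arc if it keeps its velocity. It
uses none if it changes velocity in one cyclic direction, and two if in the other.
We get $0+0=2+1$ or $2+2=0+1$, a contradiction.

(ii) The four vertices are distinct. Then $v,v',u,u'$ is a cycle of special edges
of even length in our face. If the face is $2$-dimensional, it is this
quadrilateral. Half of it is a lattice quadrilateral whose diagonals form a lattice
basis. Its area would be $1/2$, which is impossible. If the face is a facet without
free points, the midpoints of $[v,u]$ and $[v',u']$ lie on special edges, so these
segments are special edges themselves. The triangle $vuv'$ is twice a lattice
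triangle and has no interior lattice points, since they would be free. So it is
bad, and we are in the exceptional case. This proves the claim.

In a term $\pi_m$, $m\in\tau$, take the first arc that is final or whose head is
reached by more than one walk in $A_\tau$. By the claim, no other $\pi_{m'}$ uses
this arc. So the vectors $\pi_m$ are linearly independent. An affine relation among
the points of $\tau$ would give the same relation among the $\psi(m)$, hence a
non-trivial linear relation among the costs. Genericity excludes this, and $\tau$
is a simplex. A lattice triangle with no other lattice points is unimodular, so
(c) holds.

For a face with a free point, $F$ is nondegenerate on this face by Bertini's
theorem, since the coefficient of that point varies independently. For $\De$ itself
the same argument applies after rescaling all final coefficients. Every other face
is triangulated by $\psi$. Put $c_\al=\ep^{\gamma_\al}$ and let $\ep\to0$. The
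coefficient of $\chi^m$ in $F$ has order $\ep^{\psi(m)}$. The Newton polytope of the
principal determinant of a point configuration is its secondary polytope
\cite[Ch.~10]{GKZ}. So a single monomial of the principal determinant of the face
dominates, the determinant does not vanish, and $F$ is nondegenerate on the face.
This proves (a).

\medskip

{\em Step 4. The exceptional case.} Let $v_1,\dots,v_4$ be the four vertices and
put $X_i=\chi^{v_i/2}$. The non-zero lattice points of a reflexive polytope are
primitive. So, by Lemma \ref{bad}, the free points are among $\pm p$ for a single
vector $p$, and there are no other special edges. Take four nodes, one tailless
final arc for each free point, and one arc for each summand of
\begin{gather*}
w_1=\ep^3w_4+X_2+\ep X_3,\qquad w_2=\ep^3w_1+X_4,\qquad w_3=\ep^3w_2+X_3,\\
w_4=\ep^3w_3+X_1+\ep X_4,\qquad Q=X_1w_1+X_2w_3+w_2w_4 .
\end{gather*}
The summands of $Q$ are final, and the power of $\ep$ records the cost. Dividing
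all $w_k$ by $X_1$ makes the exponents integral. Each $w_k$ is a linear form involving all
four $X_i$, and $Q$ is a quadratic form.

Assign the node $1$ to the edges $12$ and $13$, the node $2$ to $24$ and $34$, the
node $3$ to $23$, and the node $4$ to $14$. Keep only the two variables of one edge.
Following the cycle $1\to2\to3\to4\to1$, one sees that each remaining summand of
$Q$ has a factor $w$ all of whose walks pass through the assigned node. This gives
(b).

The least costs $\psi_{ij}$ of the monomials $X_iX_j$ in $Q$ form the matrix
\[
\begin{pmatrix}3&0&1&0\\0&6&0&3\\1&0&7&3\\0&3&3&1\end{pmatrix}.
\]
For distinct $i,j,k$ we have $2\psi_{ij}<\psi_{ii}+\psi_{jj}$ and
$\psi_{ii}+\psi_{jk}\ne\psi_{ij}+\psi_{ik}$. So the subdivisions of the four bad
triangles use all lattice points and contain no parallelogram. Every other $2$-face
is a cone with apex $\pm p$ over one of the six edges, and is cut into two unimodular
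triangles. These inequalities survive when the zero costs are made slightly
positive. This proves (c).

The faces without free points are faces of the tetrahedron $v_1v_2v_3v_4$. For (a)
it therefore suffices that the principal minors of the symmetric matrix $(Q_{ij})$
of $Q$ do not vanish. Each has a single monomial of lowest order in $\ep$. It is
$Q_{ij}^2$ for the minors of size $2$. For the minors $123$, $124$, $134$, $234$ and
$1234$ it is, respectively,
\[
Q_{12}Q_{13}Q_{23},\qquad Q_{12}^2Q_{44},\qquad Q_{13}^2Q_{44},\qquad
Q_{23}^2Q_{44},\qquad Q_{14}^2Q_{23}^2 .
\]
This completes the proof of the Main Lemma and of the Theorem. \qed

\begin{thebibliography}{AGM}

\bibitem[AGM]{AGM} P. Aspinwall, B. Greene, D. Morrison, {\em The monomial-divisor
mirror map}, arXiv:alg-geom/9309007.

\bibitem[B]{B} V. Batyrev, {\em Dual polyhedra and mirror symmetry for Calabi--Yau
hypersurfaces in toric varieties}, J. Algebraic Geom. 3 (1994), 493--535.

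\bibitem[BKK]{BKK} P. Berglund, S. Katz, A. Klemm, {\em Mirror symmetry and the moduli
space for generic hypersurfaces in toric varieties}, arXiv:hep-th/9506091.

\bibitem[CFK]{CFK} I. Ciocan-Fontanine, B. Kim, {\em Wall-crossing in genus zero
quasimap theory and mirror maps}, Algebr. Geom. 1 (2014), 400--448.

\bibitem[Cl]{Cl} P. Clarke, {\em Duality for toric Landau--Ginzburg models},
arXiv:0803.0447.

\bibitem[CK]{CK} D. Cox, S. Katz, {\em Mirror Symmetry and Algebraic Geometry},
AMS, 1999.

\bibitem[GKZ]{GKZ} I. Gelfand, M. Kapranov, A. Zelevinsky, {\em Discriminants,
Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.

\bibitem[G1]{G1} A. Givental, {\em Equivariant Gromov--Witten invariants},
Internat. Math. Res. Notices 1996, no. 13, 613--663.

\bibitem[G2]{G2} A. Givental, {\em A mirror theorem for toric complete
intersections}, arXiv:alg-geom/9701016.

\bibitem[GK]{GK} A. Goncharov, R. Kenyon, {\em Dimers and cluster integrable
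systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 747--813.

\bibitem[HV]{HV} K. Hori, C. Vafa, {\em Mirror symmetry}, arXiv:hep-th/0002222.

\bibitem[I]{I} H. Iritani, {\em Quantum cohomology and periods}, Ann. Inst. Fourier
61 (2011), 2909--2958.

\bibitem[JSZ]{JSZ} F. Janda, N. Sultani, Y. Zhou, {\em Gromov--Witten invariants of
non-convex complete intersections in weighted projective stacks}, arXiv:2409.06193.

\bibitem[Le]{Le} T.-J. Lee, {\em On the hyperplane conjecture}, arXiv:2610.26186.

\bibitem[LLY]{LLY} B. Lian, K. Liu, S.-T. Yau, {\em Mirror principle I}, Asian J.
Math. 1 (1997), 729--763.

\bibitem[Li]{Li} P. Littelmann, {\em A Littlewood--Richardson rule for symmetrizable
Kac--Moody algebras}, Invent. Math. 116 (1994), 329--346.

\bibitem[M]{M} A. Mavlyutov, {\em Embedding of Calabi--Yau deformations into toric
varieties}, arXiv:math/0309240.

\bibitem[W]{W} J. Wang, {\em A mirror theorem for Gromov--Witten theory without
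convexity}, arXiv:1910.14440.

\bibitem[Z]{Z} Y. Zhou, {\em Quasimap wall-crossing for GIT quotients}, Invent. Math.
227 (2022), 581--660; arXiv:1911.02745.

\end{thebibliography}

\end{document}
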